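\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}

\begin{document}

\title[]{Griffiths groups of abelian sixfolds of split Weil type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex abelian sixfold of split Weil type
has Griffiths group of infinite rank in each codimension $2\leq p\leq 5$.
The imaginary quadratic field is arbitrary, and the sixfold may be defined over a number field.
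The analogous statement holds for all abelian fourfolds and fivefolds
with an imaginary quadratic action of signature $(3,1)$ or $(3,2)$.
The cycles come from the second Chern class of Markman's secant sheaves.
We detect them by specializing to the Ceresa cycle,
and obtain infinite rank by comparing their Hecke translates with their Galois conjugates.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The Griffiths group $\Griff^p(A)$ of a smooth complex projective variety $A$
is the group of homologically trivial cycles of codimension $p$ modulo algebraic equivalence.
Griffiths \cite{Gr} found that it can have elements of infinite order,
and Clemens \cite{Cl} that it can have infinite rank.
For abelian varieties, the basic example is the cycle $C-C^{-}$ of Ceresa \cite{Ce}.
By moving it with isogenies, Nori \cite{No} and Bardelli \cite{Ba} proved that
the rank is infinite for a very general abelian threefold.
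Fakhruddin \cite{Fa} did the same for a very general abelian fivefold, in codimension $3$ and $4$,
starting from Prym curves.

Keast and Kerr \cite{KK} studied the question for other Shimura families.
They showed that the Abel--Jacobi map detects no class of infinite order in the Griffiths group of
a very general abelian variety of Weil type of dimension $\geq 8$.
In dimension $6$, on the other hand, a variation of Hodge structure of Calabi--Yau type,
denoted $({\rm I}_{3,3},\omega_3)$, admits normal functions infinitesimally.
They posed the problem of realizing their infinitesimal normal functions by algebraic cycles.
For Weil sixfolds they solved it for the Prym varieties of unramified triple covers of genus $4$ curves,
where the field is $\Q(\sqrt{-3})$, and deduced infinite rank for the very general member.
This construction depends on the field, and Nori's argument needs a very general member.
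Over $\bar{\Q}$, infinite generation has been obtained for particular varieties by arithmetic methods,
beginning with Schoen \cite{Sc1}, \cite{Sc2}.

In this paper we remove both restrictions for sixfolds of split Weil type.
Let $K\subset\C$ be an imaginary quadratic field acting on an abelian variety $A$ up to isogeny.
The \textit{signature} of the action is the pair of multiplicities of the two embeddings of $K$ in $H^{1,0}(A)$.
A sixfold of signature $(3,3)$ is of \textit{split Weil type} if, for some polarization compatible with $K$,
the Hermitian $K$-space $H_1(A,\Q)$ has a $3$-dimensional isotropic subspace.
For each $K$ these sixfolds form $9$-dimensional families.

\begin{theorem}\label{thm: intro}
Let $A$ be a complex abelian variety with an action of an imaginary quadratic field.
Assume that $A$ is a sixfold of split Weil type, or that the signature is $(3,2)$ or $(3,1)$.
Then $\Griff^p(A)\otimes\Q$ is infinite-dimensional for every $2\leq p\leq \dim A-1$.
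\end{theorem}

There is no genericity assumption on $A$.
For the remaining values of $p$ the Griffiths group is zero.
We do not treat non-split sixfolds or fourfolds of signature $(2,2)$.

The proof has a geometric half and an arithmetic half.
In the first half (Theorem \ref{thm: family}) we realize the normal function of Keast and Kerr
on the split family, for every $K$.
Let $X$ be the Jacobian of a curve $C$ of genus $3$.
To prove that Weil classes are algebraic, Markman \cite{Ma} built a sheaf on $X\times\hat{X}$
out of translates of $C$ and $C^{-}$, and showed that it deforms, as a twisted sheaf, in all nine directions.
He uses the cohomology class of its Chern character.
We use the homologically trivial part instead, and find that on $X\times\hat{X}$ it contains the Ceresa cycle.
A monodromy argument carries the nontriviality from this one fiber to the whole family.

In the second half we fix $A$ and bring these cycles to $A$ by isogenies, as in \cite{No}.
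If the resulting classes had finite rank, they would all be invariant under a single Galois group.
Serre's theorem on homotheties bounds the torsion in the resulting relations, uniformly in the isogeny.
This forces certain real analytic functions to take rational values with small denominators
at many nearby rational points, which is impossible.
The use of homotheties to bound torsion is familiar from the Manin--Mumford conjecture (see \cite{Hi}).
The last step is the divided difference argument of D\"orge \cite{Do}.

We collect what we need on Weil families in \S \ref{sec: Weil}, and on normal functions in \S \ref{sec: NF}.
The geometric half of the proof occupies \S \ref{sec: cycle}, and the arithmetic half \S \ref{sec: rank}.

\section{Abelian varieties of Weil type}\label{sec: Weil}

In this section we set up the split family; see \cite{vG} for background.
We write $K=\Q(\lambda)$ with $\lambda=\sqrt{-d}$.
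Replacing $d$ by $4d$, we may assume that $d$ is an even integer $\geq 4$.

\subsection{The split family}\label{ssec: family}

If $K$ acts on an abelian variety $B$, then $H^1(B,K)=W\oplus\bar{W}$,
where $k\in K$ acts by $k$ on $W$ and by $\bar{k}$ on $\bar{W}$.
A polarization is \textit{compatible} if its class lies in $W\wedge\bar{W}$.
It then determines a Hermitian form $H$ on the $K$-space $H_1(B,\Q)$,
whose signature is that of the action.

Our model is $X\times X$, where $(X,\Theta)$ is a principally polarized abelian threefold.
Let $x$, $\xi$ be the two projections.
For $\alpha\in H^{\ast}(X,\C)$ and $a,b\in K$, we write $\alpha(ax+b\xi)$ for the image of $\alpha$
under the algebra homomorphism which is $ax^{\ast}+b\xi^{\ast}$ on $H^1$.
We let $\lambda$ act by $(x,\xi)\mapsto(\xi,-dx)$. Then
\begin{equation}\label{eqn: model}
W=\{\, \alpha(\xi+\lambda x) \mid \alpha\in H^1(X,K) \,\}, \qquad h=d\,\Theta(x)+\Theta(\xi)
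\end{equation}
are the eigenspace and a compatible polarization.
This is of split Weil type, because a Lagrangian subspace of $H_1(X,\Q)$ spans an isotropic $K$-subspace.
The lattice $\Lambda=H_1(X\times X,\Z)$, with $\lambda$ and $h$, does not depend on $X$ up to isomorphism.
We regard $W$ as a subspace of $\Lambda^{\vee}\otimes K$.

Let $U$ and $G$ be the unitary and the special unitary group of $(\Lambda_{\Q},H)$, as algebraic groups over $\Q$.
Thus $G(\R)\simeq {\rm SU}(3,3)$ and $G(\C)={\rm SL}(W_{\C})$.
Let $D$ be the space of $K$-linear complex structures on $\Lambda_{\R}$ polarized by $h$.
The group $G(\R)$ acts transitively on $D$ with compact stabilizers.
A point $\tau\in D$ gives a sixfold $B_{\tau}=\Lambda_{\R}/\Lambda$,
and $\tau\mapsto W_{\C}\cap H^{1,0}(B_{\tau})$ embeds $D$ as an open set of ${\rm Gr}(3,W_{\C})$. We put
\begin{equation*}
\ell_{\tau}={\wedge}^3 \bigl(W_{\C}\cap H^{1,0}(B_{\tau})\bigr) \; \subset \; {\wedge}^3W_{\C}\cap H^{3,0}(B_{\tau}).
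\end{equation*}
This line is the $(3,0)$-part of ${\wedge}^3W_{\C}$, which is the variation $({\rm I}_{3,3},\omega_3)$ of \cite{KK}.

Let $U(\Z)$ be the stabilizer of $\Lambda$ in $U(\Q)$,
and let $\Gamma$ be the subgroup of $G(\Q)\cap U(\Z)$ acting trivially on $\Lambda/3\Lambda$.
It has finite index in $U(\Z)$.
Then $S=\Gamma\backslash D$ is a smooth quasi-projective variety,
and the $B_{\tau}$ form an abelian scheme $\mathfrak{B}\to S$ with an action of $\lambda$.
After doubling $h$, we may regard it as the class of a relatively ample line bundle on $\mathfrak{B}$.

All three cases of Theorem \ref{thm: intro} are governed by this family.

\begin{lemma}\label{lem: reduction}
Let $A$ be as in Theorem \ref{thm: intro}.
There are a point $\tau_0\in D$, a surjective homomorphism $\pi\colon B_{\tau_0}\to A$
and a polarization $h_A$ of $A$ such that $\ell_{\tau_0}\subset \pi^{\ast}H^{3,0}(A)$ and
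\begin{equation}\label{eqn: reduction}
\pi_{\ast}\bigl(h^3\cdot\Griff^2(B_{\tau_0})_{\Q}\bigr) \; \subset \; h_A^{\dim A-3}\cdot \Griff^2(A)_{\Q}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h_A$ be a compatible polarization, split if $\dim A=6$, and put $e=6-\dim A$.
After conjugating the action if necessary, the part of $H^{1,0}(A)$ on which $k\in K$ acts by $k$ has dimension $3$.
Let $A'=E^e$, where $E$ is an elliptic curve with a $K$-action such that $k$ acts on $H^{1,0}(E)$ by $\bar{k}$.
Let $h'$ be a product polarization on $A'$.
Then $A\times A'$ has signature $(3,3)$.
If $e>0$, we rescale $h'$ on one factor so that the discriminant of the Hermitian form becomes $-1$ modulo norms.
By Landherr's theorem, a Hermitian space over $K$ is determined by its signature and discriminant.
So $H_1(A\times A',\Q)$ is isometric to $\Lambda_{\Q}$.
This gives $\tau_0$ and a $K$-linear isogeny $B_{\tau_0}\to A\times A'$ which respects the polarizations up to a scalar.
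Its first component $\pi$ satisfies $\ell_{\tau_0}\subset \pi^{\ast}H^{3,0}(A)$.

For a homologically trivial $y\in\CH^2(A\times A')$ we have
\begin{equation*}
{\rm pr}_{A\ast}\bigl(y\cdot(h_A+h')^3\bigr)=\sum_{j=0}^{e}\binom{3}{j}\,h_A^{3-j}\cdot{\rm pr}_{A\ast}(y\cdot h'^{\,j}).
\end{equation*}
For $j<e$ the cycle ${\rm pr}_{A\ast}(y\cdot h'^{\,j})$ is homologically trivial of codimension $\leq 1$,
hence algebraically trivial.
For $j=e$ it has codimension $2$. This proves \eqref{eqn: reduction}.
\end{proof}

\subsection{Homogeneous functions}\label{ssec: homogeneous}

For an open set $\Omega\subset D$, let $\hat{\Omega}$ be the set of nonzero vectors in the lines $\ell_{\tau}$, $\tau\in\Omega$.

\begin{definition}
A \textit{homogeneous function} on $\Omega$ is a holomorphic function on $\hat{\Omega}$ which is homogeneous of degree $1$.
We call it \textit{linear} if it is the restriction of a linear form on ${\wedge}^3W_{\C}$.
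\end{definition}

A \textit{transvection} is a nonzero element of ${\rm Lie}(G)$ of the form
$v\mapsto a\lambda H(v,e)e$, where $a\in\Q$ and $e\in\Lambda_{\Q}$ is isotropic.
(We take $H$ to be $K$-linear in the first variable.)
It has square zero, and it acts on $W$ with rank $1$.
The transvections span ${\rm Lie}(G)$, since their span is a nonzero ideal.
Linearity can be tested along a single transvection.

\begin{lemma}\label{lem: fourth}
Let $N$ be a transvection and $u(s)=1+sN$. Fix $\tau_0\in D$ and $0\ne\omega_0\in\ell_{\tau_0}$.
Let $\varphi$ be a homogeneous function on a connected open set $\Omega$.
If $\varphi$ is not linear, then
\begin{equation}\label{eqn: fourth}
\frac{d^4}{ds^4}\Big|_{s=0}\varphi\bigl(g\,u(s)\,\omega_0\bigr)\ne 0
\end{equation}
for all $g$ in a dense open subset of $\{ g\in G(\R)\mid g\tau_0\in\Omega\}$.
\end{lemma}

\begin{proof}
Write $\omega_0=e_1\wedge e_2\wedge e_3$ with $Ne_2=Ne_3=0$, and put $e_4=Ne_1$.
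Then $u(s)\omega_0=(e_1+se_4)\wedge e_2\wedge e_3$.
The vectors $e_1,\dots,e_4$ are independent, for otherwise the noncompact group $u(\R)$ would fix $\tau_0$.
Consider the function
\begin{equation*}
\Psi(a_1,a_2,a_3)=\varphi(a_1\wedge a_2\wedge a_3).
\end{equation*}
Its domain is an open set of $W_{\C}^3$, which is a ${\rm GL}_3(\C)$-bundle over $\Omega$ and so is connected.
The left side of \eqref{eqn: fourth} is the fourth derivative of $\Psi$ in the variable $a_1$,
in the direction $ge_4$, at the point $(ge_1,ge_2,ge_3)$.

Suppose that it vanishes on a nonempty open set of $G(\R)$.
Being holomorphic in $g$, it vanishes on a nonempty open set of ${\rm SL}(W_{\C})$.
The map $g\mapsto(ge_1,\dots,ge_4)$ is open, so all fourth derivatives of $\Psi$ in $a_1$ vanish identically.
The third and the second derivatives in $a_1$ are homogeneous in $a_1$ of degree $-2$ and $-1$,
so they vanish in turn by Euler's identity.
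As $\Psi$ is alternating, the same holds for $a_2$ and $a_3$.
Hence $\Psi$ is an alternating trilinear form, that is, $\varphi$ is linear.
\end{proof}

\section{Griffiths groups and normal functions}\label{sec: NF}

In this section we fix our conventions for Abel--Jacobi maps,
and put Ceresa's theorem in the form that we need.
A general reference is \cite{Vo}.

\subsection{Abel--Jacobi maps}\label{ssec: AJ}

Let $A$ be an abelian variety.
We view its intermediate Jacobians as the real tori $H^{2p-1}(A,\R)/H^{2p-1}(A,\Z)$.
For $1$-cycles, this is
\begin{equation*}
J(A)=H_3(A,\R)/H_3(A,\Z).
\end{equation*}
If a $1$-cycle $z$ bounds a chain $R$, then $\AJ(z)$ is represented by the real class $\nu$
such that $\langle\nu,\omega\rangle=\int_R\omega$ for all $\omega\in F^2H^3(A)$.
The algebraically trivial $1$-cycles form a divisible subgroup of $\CH_1(A)$.
Their image is a subtorus $J_{alg}(A)$ whose tangent space is annihilated by $H^{3,0}(A)$.
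Let $H^3_{tr}(A)\subset H^3(A,\Z)$ be the group of characters $J(A)\to\R/\Z$ which vanish on $J_{alg}(A)$. Then
\begin{equation}\label{eqn: tr}
H^{3,0}(A)\subset H^3_{tr}(A)\otimes\C .
\end{equation}

Since $-1$ acts trivially on even cohomology, we can attach to any $\alpha\in\CH^{\ast}(A)_{\Q}$ the invariant
\begin{equation*}
{\rm aj}(\alpha)=\tfrac{1}{2}\AJ\bigl(\alpha-[-1]^{\ast}\alpha\bigr) \; \in \; H^{odd}(A,\Q)\otimes_{\Q}\R/\Q.
\end{equation*}
It commutes with pullback and pushforward by homomorphisms.
Decomposing into even and odd parts for $[-1]^{\ast}$, and using that
$\AJ(\alpha\beta)=\AJ(\alpha)\cup[\beta]$ for homologically trivial $\alpha$, we get
\begin{equation}\label{eqn: Leibniz}
{\rm aj}(\alpha\beta)={\rm aj}(\alpha)\cup[\beta]+[\alpha]\cup{\rm aj}(\beta).
\end{equation}

\subsection{Normal functions}\label{ssec: normal function}

Let $\mathfrak{A}\to T$ be a projective abelian scheme over a smooth connected variety.
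Let $z$ be a class in the Chow group of $\mathfrak{A}$ whose restrictions $z_t$ to the fibers are homologically trivial $1$-cycles.
Then $t\mapsto\AJ(z_t)$ is a normal function (see \cite{EZ}).
On the universal cover $\tilde{T}$, where the homology of the fibers is trivialized,
it lifts to a real analytic map $\nu\colon\tilde{T}\to H_3(\mathfrak{A}_{t_0},\R)$.
If $\omega$ is a local holomorphic section of the bundle $H^{3,0}$,
then $\langle\nu,\omega\rangle$ is holomorphic, and horizontality says that
\begin{equation}\label{eqn: horizontal}
d\langle\nu,\omega\rangle=\langle\nu,\nabla\omega\rangle.
\end{equation}
The following is a version of the monodromy argument of Griffiths.

\begin{lemma}\label{lem: monodromy}
Let $k$ be $\Q$ or $K$.
Let $V\subset H^3(\mathfrak{A}_{t_0},k)$ be a subspace stable under monodromy,
such that $V^{\vee}$ has no nonzero invariant vector.
Assume that the spaces $V_{\C}\cap H^{3,0}(\mathfrak{A}_t)$, $t\in\tilde{T}$, form a holomorphic line bundle and span $V_{\C}$.
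Suppose that $v\in V_{\C}^{\vee}$ satisfies
\begin{equation*}
\langle\nu(t),\omega\rangle=v(\omega), \qquad \omega\in V_{\C}\cap H^{3,0}(\mathfrak{A}_t),
\end{equation*}
for all $t$ in a nonempty open set of $\tilde{T}$.
Then this holds for all $t\in\tilde{T}$, and $v$ belongs to the $k$-space $V^{\vee}$.
\end{lemma}

\begin{proof}
The first assertion follows by analytic continuation.
For $\gamma\in\pi_1(T)$, the difference $\nu(\gamma t)-\gamma\nu(t)$ is a constant integral class.
Since the lines span $V_{\C}$, its restriction to $V_{\C}$ is $v-\gamma v$. So $v-\gamma v\in V^{\vee}$.
Therefore, for each $\sigma\in\Aut(\C/k)$ acting on the coefficients, $\sigma v-v$ is invariant under monodromy, hence zero.
\end{proof}

\subsection{The Ceresa cycle}\label{ssec: Ceresa}

Let $C$ be a curve of genus $3$, embedded in its Jacobian $X$.
Let $P\subset H^3(X,\Q)$ be the primitive part.
It is an absolutely irreducible representation of ${\rm Sp}={\rm Sp}(H^1(X,\Q))$,
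and $H^{odd}(X,\Q)$ is the sum of $P$ and three copies of $H^1(X,\Q)$. Let
\begin{equation*}
c\;\in\; P\otimes\R/\Q
\end{equation*}
be the $P$-component of ${\rm aj}([C])$.
Translating $C$ changes ${\rm aj}([C])$ by an element of $\Theta\cup H^1\otimes\R/\Q$, so it does not change $c$.
Ceresa's theorem \cite{Ce} states that $c\ne0$ for very general $C$.
Let $\omega_X$ be a generator of $H^{3,0}(X)$, and let ${\rm Per}_K\subset\C$ be the $K$-span of its periods.

\begin{lemma}\label{lem: Ceresa}
For very general $C$, we have $\int_Xc\cup\omega_X\ne0$ in $\C/{\rm Per}_K$.
\end{lemma}

\begin{proof}
Let $T$ be the moduli space of pointed non-hyperelliptic curves of genus $3$ with symplectic level $3$ structure,
and let $\nu$ be the lift attached to $C-C^{-}$.
Suppose that the assertion fails.
Since $P_K^{\vee}$ is countable, there is $v\in P_K^{\vee}$ with $\langle\nu,\omega_X\rangle=v(\omega_X)$ on all of $\tilde{T}$.
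The monodromy group has finite index in ${\rm Sp}_6(\Z)$.
So Lemma \ref{lem: monodromy} applies with $k=\Q$ and $V=P$, and $v$ is rational.
By \eqref{eqn: horizontal}, the real linear form $\nu-v$ on $P_{\R}$ annihilates $\omega_X$ and its first derivatives.
These span $F^2P_{\C}$, because the period map of $T$ is submersive.
Thus $\nu=v$ on $P_{\R}$. This gives $c=0$ for all $C$, contrary to Ceresa's theorem.
\end{proof}

\section{Cycles attached to secant sheaves}\label{sec: cycle}

In this section we construct a family of cycles over a cover of $S$,
and prove its nontriviality by evaluating it on one special fiber.

\subsection{Markman's sheaf}\label{ssec: Markman}

Let $X$ be the Jacobian of a curve $C$ of genus $3$, with theta divisor $\Theta$,
and let $\mathcal{P}$ be the Poincar\'e bundle on $X\times\hat{X}$.
Orlov's equivalence $\Phi\colon D^b(X\times X)\to D^b(X\times\hat{X})$ is
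the pullback by $(x,y)\mapsto(x+y,y)$, followed by the Fourier transform in $y$ with kernel $\mathcal{P}^{-1}[3]$.
We identify $\hat{X}$ with $X$ in such a way that $c_1(\mathcal{P})$ is the class
\begin{equation*}
\Theta(y,\xi):=\Theta(y+\xi)-\Theta(y)-\Theta(\xi).
\end{equation*}
The structure of Weil type on $X\times\hat{X}$ used in \cite[\S 1.2]{Ma} is then \eqref{eqn: model},
up to conjugating $K$ and rescaling $h$.
So $X\times\hat{X}=B_{\tau_C}$ for a point $\tau_C\in D$.

\begin{theorem}[Markman {\cite[Theorem 1.4.1, \S 1.5 and \S 9.3]{Ma}}]\label{thm: Markman}
Let $C$ be general.
There are disjoint translates $C_1,\dots,C_{d+1}$ of $C$ and disjoint translates $C'_1,\dots,C'_{d+1}$ of $C^{-}$
with the following properties. Put
\begin{equation*}
F_1=\mathcal{I}_{\cup C_i}(\Theta), \qquad F_2=\mathcal{I}_{\cup C_i'}(\Theta), \qquad \mathcal{G}=\Phi(F_2\boxtimes F_1).
\end{equation*}
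\begin{enumerate}
\item The derived dual of $\mathcal{G}$ is $\mathcal{E}[-2]$ for a reflexive sheaf $\mathcal{E}$ of rank $8d$.
\item There are an isogeny $q\colon X\times\hat{X}\to Y$ and a twisted coherent sheaf $\mathcal{E}'$ on $Y$
such that $q^{\ast}\mathcal{E}'$ is the tensor product of $\mathcal{E}$ with a twisted line bundle.
\item The sheaf $\mathcal{E}'$ deforms, as a twisted sheaf, over the family $B_{\tau}/\ker q$,
where $\tau$ runs through a neighborhood of $\tau_C$ in $D$.
\end{enumerate}
\end{theorem}

Part (3) rests on a twisted form of the semiregularity theorem of Buchweitz and Flenner \cite{BF};
see \cite[\S 7.4]{Ma}, and also \cite{Pe}.
We fix a curve $C$ for which both Theorem \ref{thm: Markman} and Lemma \ref{lem: Ceresa} hold.

\subsection{Construction of a cycle family}\label{ssec: cycle family}

Let $\Omega$ be a small neighborhood of $\tau_C$.
The derived endomorphism complex of the deformation of $\mathcal{E}'$ is untwisted.
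Its pullback to $\mathfrak{B}_{\Omega}$ is a bounded complex with coherent cohomology,
whose derived restriction to $X\times\hat{X}$ is $\mathcal{G}\otimes\mathcal{G}^{\vee}$.
The manifold $\mathfrak{B}_{\Omega}$ is projective over $\Omega$.
So, after shrinking $\Omega$, each cohomology sheaf has a finite resolution by vector bundles.
We obtain holomorphic vector bundles $E^{+}$, $E^{-}$ on $\mathfrak{B}_{\Omega}$
such that $[E^{+}]-[E^{-}]$ restricts to $[\mathcal{G}\otimes\mathcal{G}^{\vee}]$ in $K_0(X\times\hat{X})$.

Next we make this family algebraic.
Shrinking $\Omega$ again, we write $E^{\pm}$ as quotients of direct sums of a negative power of the relatively ample bundle.
This defines a holomorphic map, over $S$, from $\Omega$ to a fiber product of two relative Quot schemes of $\mathfrak{B}\to S$
(see \cite[\S 5]{Si}).
Its image lies in the open subscheme where both quotients are locally free.
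The Zariski closure of the image in this subscheme is irreducible and dominates $S$.
Let $T_1$ be a resolution of it.
Then $T_1$ is a smooth connected variety dominating $S$,
and $\mathfrak{B}_{T_1}$ carries two algebraic vector bundles, again denoted by $E^{\pm}$.
There is a point $t_C\in T_1$ over the image of $\tau_C$ at which their difference is $[\mathcal{G}\otimes\mathcal{G}^{\vee}]$.
We define
\begin{equation*}
y=(1-[-1]^{\ast})\bigl(2\,\ch_2(E^{+})-2\,\ch_2(E^{-})\bigr)\in\CH^2(\mathfrak{B}_{T_1}), \qquad z=h^3\cdot y,
\end{equation*}
where $2\,\ch_2$ stands for $c_1^2-2c_2$.
Both classes are homologically trivial on the fibers, and $z$ is a family of $1$-cycles.

\subsection{The special fiber}\label{ssec: special}

The line $\ell_{\tau_C}$ is generated by $\omega_X(\xi+\lambda x)$.
The periods of this form lie in ${\rm Per}_K$.

\begin{lemma}\label{lem: special}
We have $\langle\AJ(z_{t_C}),\,\omega_X(\xi+\lambda x)\rangle\ne0$ in $\C/{\rm Per}_K$.
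\end{lemma}

\begin{proof}
The group ${\rm Sp}$ acts on the cohomology of all powers of $X$.
A subscript $P$ will denote the $P$-isotypic component.

We begin on $X$.
Since $[C]=\Theta^2/2$ and $\chi(\mathcal{O}_C)=-2$, both $\ch(F_1)$ and $\ch(F_2)$ have cohomology class
\begin{equation}\label{eqn: w}
w=1+\Theta-d\,\frac{\Theta^2}{2}-d\,\frac{\Theta^3}{6}
=\sum_{\mu=\pm\lambda}\frac{1+\mu^{-1}}{2}\,e^{\mu\Theta}.
\end{equation}
The invariants ${\rm aj}$ of $\Theta$ and of $0$-cycles have no $P$-component,
and $\Theta\cup P=0$.
As ${\rm aj}([C^{-}])=-{\rm aj}([C])$, we get from \eqref{eqn: Leibniz} that
\begin{equation*}
{\rm aj}(\ch F_1)_P=-(d+1)c, \qquad {\rm aj}(\ch F_2)_P=(d+1)c.
\end{equation*}
The action of $\Phi$ on cohomology is the ${\rm Sp}$-equivariant map
\begin{equation*}
\Phi^H(\alpha\otimes\beta)=-\int_y\alpha(x+y)\,\beta(y)\,e^{-\Theta(y,\xi)},
\end{equation*}
where $\int_y$ is integration along the $y$-factor.
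The bundle $\mathcal{P}$ is symmetric, so ${\rm aj}(\ch\,\mathcal{P})=0$.
By Grothendieck--Riemann--Roch and \eqref{eqn: Leibniz}, it follows that
\begin{equation}\label{eqn: aj G}
{\rm aj}(\ch\,\mathcal{G})_P=(d+1)\,\Phi^H(c\otimes w-w\otimes c).
\end{equation}

We now compute the right side. Let $\alpha\in P$ and $\mu=\pm\lambda$.
If $s$ is a $K$-linear combination of $x$ and $\xi$, then $\int_y$ is invariant under the substitution $y\mapsto y+s$.
Indeed, this is clear for integer coefficients, and it is a polynomial identity in the coefficients.
Moreover,
\begin{equation*}
\int_y\alpha(s+y)\,e^{\mu\Theta(y)}=\mu^3\alpha(s).
\end{equation*}
Here the term $\Theta^3/6$ gives the right side, the term $\Theta^2/2$ gives an equivariant map $P\to H^1$, which must be zero,
and the other terms vanish for degree reasons.
We complete the square:
\begin{equation*}
\mu\Theta(y)-\Theta(y,\xi)=\mu\Theta(y-\mu^{-1}\xi)-\mu^{-1}\Theta(\xi).
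\end{equation*}
This gives the first of the following formulas, and also the second after the substitution $y\mapsto y-x$:
\begin{align*}
\Phi^H(\alpha\otimes e^{\mu\Theta})&=-e^{-\Theta(\xi)/\mu}\,\alpha(\xi+\mu x),\\
\Phi^H(e^{\mu\Theta}\otimes\alpha)&=-e^{\Theta(x,\xi)-\Theta(\xi)/\mu}\,\alpha(\xi-\mu x).
\end{align*}
Inserting \eqref{eqn: w} in \eqref{eqn: aj G} and taking the part of degree $3$, we find
\begin{equation}\label{eqn: ch2}
{\rm aj}(\ch_2\,\mathcal{G})_P=\frac{d+1}{\lambda}\bigl(c(\xi-\lambda x)-c(\xi+\lambda x)\bigr).
\end{equation}
We have $\ch_2(\mathcal{G}\otimes\mathcal{G}^{\vee})=16d\,\ch_2(\mathcal{G})-\ch_1(\mathcal{G})^2$.
The cohomology class of $\ch_1(\mathcal{G})$ is ${\rm Sp}$-invariant and ${\rm aj}(\ch_1\mathcal{G})$ has degree $1$,
so ${\rm aj}(\ch_1(\mathcal{G})^2)_P=0$.
Hence $\AJ(y_{t_C})_P$ is $64d$ times \eqref{eqn: ch2}, modulo rational classes.

It remains to pair with $h^3\cup\omega_X(\xi+\lambda x)$. The pairing
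\begin{equation*}
H^3(X\times X,K)\times P_K\to K, \qquad (\zeta,\beta)\mapsto\int\zeta\cup h^3\cup\beta(\xi+\lambda x)
\end{equation*}
is ${\rm Sp}$-invariant, so it depends only on $\zeta_P$.
It vanishes for $\zeta=\alpha(\xi+\lambda x)$, because $h\in W\wedge\bar{W}$ and ${\wedge}^9W=0$.
For $\zeta=\alpha(\xi-\lambda x)$, Schur's lemma shows that it equals $\kappa\int_X\alpha\cup\beta$ for a constant $\kappa\in K$.
Taking $\beta=\omega_X$ and $\alpha=\bar{\omega}_X$, we see from the Hodge--Riemann relations that $\kappa\ne0$.
Therefore the number in the lemma is a $K^{\times}$-multiple of $\int_Xc\cup\omega_X$ modulo ${\rm Per}_K$.
It is nonzero by Lemma \ref{lem: Ceresa}.
\end{proof}

\subsection{Nontriviality}\label{ssec: nontriviality}

We choose a locally closed irreducible subvariety $T\subset T_1$, contained in the smooth locus of $T_1\to S$,
which is finite and \'etale over a Zariski open set $S^{\circ}\subset S$.
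We restrict $y$ and $z$ to $\mathfrak{B}_T$.
Let $D^{\circ}\subset D$ be the inverse image of $S^{\circ}$.

\begin{definition}
Let $\Omega\subset D^{\circ}$ be a simply connected domain, and let $\iota\colon\Omega\to T$ be a lift of $\Omega\to S$.
Let $\nu\colon\Omega\to{\wedge}^3\Lambda_{\R}$ be a continuous lift of $\tau\mapsto\AJ(z_{\iota(\tau)})$.
We call the homogeneous function
\begin{equation*}
\varphi(\omega)=\langle\nu(\tau),\omega\rangle, \qquad \omega\in\ell_{\tau},
\end{equation*}
a \textit{branch} of $z$. Up to linear functions, it depends only on $\iota$.
\end{definition}

\begin{theorem}\label{thm: family}
No branch of $z$ is linear.
In particular, the component of the normal function of $z$ dual to
${\wedge}^3W\oplus{\wedge}^3\bar{W}$ is non-torsion.
\end{theorem}

\begin{proof}
Suppose that a branch is the restriction of a linear form $v$.
Let $\nu$ be the corresponding lift of the normal function of $z$ on $\tilde{T}_1$.
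By \eqref{eqn: horizontal}, the function $\langle\nu,\omega\rangle$ is locally constant
along the fibers of $\tilde{T}_1\to D$ in the smooth locus.
So it equals $v(\omega)$ on a nonempty open set of $\tilde{T}_1$.
Since $T_1\to S$ is dominant, the monodromy group has finite index in $\Gamma$.
By Borel's density theorem it is Zariski dense in ${\rm SL}(W_{\C})$.
Hence Lemma \ref{lem: monodromy} applies with $k=K$ and $V={\wedge}^3W$.
We conclude that $v$ is defined over $K$, and that the equality also holds over $t_C$.
But then $v(\omega_X(\xi+\lambda x))\in{\rm Per}_K$, which contradicts Lemma \ref{lem: special}.
\end{proof}

\section{Infinite rank}\label{sec: rank}

In this section we deduce Theorem \ref{thm: intro} from Theorem \ref{thm: family}.
We fix $A$, $\tau_0$ and $\pi$ as in Lemma \ref{lem: reduction}, and write $B=B_{\tau_0}$.

\subsection{Cycles on $A$}\label{ssec: pairs}

Let $n>0$ be an integer.
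An \textit{$n$-pair} $(t,f)$ consists of a point $t\in T(\C)$ and a $K$-linear isogeny
$f\colon\mathfrak{B}_t\to B$ such that $f^{\ast}h=n^2h$ in the N\'eron--Severi group.
It gives a homologically trivial $1$-cycle
\begin{equation*}
Z(t,f)=\pi_{\ast}f_{\ast}z_t\;\in\;\CH_1(A).
\end{equation*}
Identify $\mathfrak{B}_t$ with $B_{\tau}$ for some $\tau\in D^{\circ}$ having the same image in $S$.
Then $f$ acts on $H_1$ by $ng^{-1}$ for an element $g\in U(\Q)$, and $\tau=g\tau_0$.
Another choice of $\tau$ multiplies $g$ on the left by an element of $\Gamma$.
Conversely, let $g\in U(\Q)$ satisfy $ng^{-1}\Lambda\subset\Lambda$.
Then any point of $T$ over the image of $g\tau_0$ gives an $n$-pair.
If $\nu\in{\wedge}^3\Lambda_{\R}$ represents $\AJ(z_t)$, then
\begin{equation}\label{eqn: AJ pair}
\AJ(Z(t,f))=n^3\,\pi_{\ast}(g^{-1}\nu).
\end{equation}

\begin{theorem}\label{thm: rank}
The cycles $Z(t,f)$ span an infinite-dimensional subspace of $\Griff^{\dim A-1}(A)_{\Q}$.
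\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: intro}]
By the projection formula and \eqref{eqn: reduction},
these cycles lie in $h_A^{\dim A-3}\cdot\Griff^2(A)_{\Q}$, which is therefore infinite-dimensional.
Multiplication by $h_A^{\dim A-3}$ on $\Griff^2(A)_{\Q}$ factors through $\Griff^p(A)_{\Q}$ for each $2\leq p\leq\dim A-1$.
\end{proof}

We prove Theorem \ref{thm: rank} in \S \ref{ssec: proof}, after two preparations.
The first says that a branch differs from all its distant Hecke translates.
The second concerns the Galois action.

\subsection{Hecke translates of the branches}\label{ssec: Hecke}

\begin{lemma}\label{lem: Hecke}
There is an integer $m>0$ with the following property.
Let $\gamma\in U(\Q)$, let $\varphi$ be a branch near a point $\tau$, and let $\varphi'$ be a branch near $\gamma\tau$.
If $\varphi-\varphi'\circ\gamma$ is linear, then $m\gamma^{-1}\Lambda\subset\Lambda$.
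\end{lemma}

\begin{proof}
Let $\mathcal{L}\to D$ be the \'etale space of germs of homogeneous functions modulo linear functions.
It is Hausdorff by the identity theorem, and each element of $U(\R)$ acts on it.
The germs of the branches form a $\Gamma$-stable open subset $\mathcal{Y}$, which is the image of $T\times_SD$.
The latter space is a finite covering of the connected manifold $D^{\circ}$.
So $\mathcal{Y}$ has finite fibers over $D^{\circ}$, has finitely many components, and is closed in $\mathcal{L}|_{D^{\circ}}$.
Let $\mathcal{L}_1,\dots,\mathcal{L}_k$ be the connected components of $\mathcal{L}$ which meet $\mathcal{Y}$.
Each $\mathcal{L}_i|_{D^{\circ}}$ is the complement of a proper analytic subset in $\mathcal{L}_i$.
Hence it is connected, and so it is contained in $\mathcal{Y}$.

If $\gamma$ is as in the lemma, then $\gamma^{-1}$ maps some $\mathcal{L}_i$ to some $\mathcal{L}_j$.
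So it suffices to show that the stabilizer $\Sigma_i$ of $\mathcal{L}_i$ in $U(\Q)$ is commensurable with $\Gamma$.
As $\Gamma$ permutes the $\mathcal{L}_j$, the group $\Sigma_i$ contains a subgroup of finite index of $\Gamma$,
which is a lattice in $U(\R)$.
Thus we only need to show that $\Sigma_i$ is discrete.

Suppose not, and let $\mathfrak{h}\ne0$ be the Lie algebra of its closure in $U(\R)$.
By Borel's density theorem, $\mathfrak{h}$ is stable under $G(\R)$.
So it contains the center of $\mathfrak{u}(3,3)$ or it contains $\mathfrak{su}(3,3)$.
Take a branch $\varphi$ whose germs lie in $\mathcal{L}_i$, and a small ball which is relatively compact in its domain.
For $g\in\Sigma_i$ near $1$, the function $\varphi\circ g$ agrees on this ball, modulo linear functions,
with one of the finitely many branches there.
Agreement with a given branch is a closed condition on $g$.
So the same holds for $g$ near $1$ in the closure of $\Sigma_i$.
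By connectedness, $\varphi\circ\exp(Y)-\varphi$ is linear for all small $Y\in\mathfrak{h}$.
Hence the derivative $Y\varphi$ is linear for all $Y\in\mathfrak{h}$.

If $Y\ne0$ is central, then $Y\varphi$ is a nonzero multiple of $\varphi$, so $\varphi$ is linear.
If $\mathfrak{h}\supset\mathfrak{su}(3,3)$, we take $Y=gNg^{-1}$ in the notation of Lemma \ref{lem: fourth}.
Since $u(s)\omega_0$ is affine in $s$, so is
\begin{equation*}
\frac{d}{ds}\varphi(g\,u(s)\,\omega_0)=(Y\varphi)(g\,u(s)\,\omega_0).
\end{equation*}
By Lemma \ref{lem: fourth}, $\varphi$ is again linear.
Both cases contradict Theorem \ref{thm: family}.
\end{proof}

\subsection{The Galois action}\label{ssec: Galois}

Let $L\subset\C$ be a finitely generated field over which
$\mathfrak{B}_T\to T$, $z$, $B$, $A$, $\pi$, the $K$-actions and the polarizations are defined,
and over which the points of $B[6]$ are rational.
The group $\Aut(\C/L)$ acts on the $n$-pairs and on the Chow and Griffiths groups of $A$,
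and $\sigma Z(t,f)=Z(\sigma t,\sigma f)$.
Let $\rho=(\rho_{\ell})_{\ell}$ be its action on the Tate module
$\hat{\Lambda}=\prod_{\ell}\Lambda_{\ell}$ of $B$.
If $(t,f)$ is given by $g\in U(\Q)$ and $(\sigma t,\sigma f)$ is given by $g'$,
then comparing the images of the Tate modules under $f$ and $\sigma f$ shows that
\begin{equation}\label{eqn: conjugate lattice}
g'^{-1}\hat{\Lambda}=\rho(\sigma)\,g^{-1}\hat{\Lambda}.
\end{equation}

We use three known results.
\begin{enumerate}
\item[(S)] (Serre; see \cite[Th\'eor\`eme 3]{Wi}.)
There is an integer $b>0$ such that the image of $\rho$ contains the scalar $a^b$ for every $a\in\hat{\Z}^{\times}$.
This is stated over number fields.
It holds over $L$ because the image of $\rho$ contains the Galois image of any good specialization of $B$ to a number field.
\item[(F)] (Faltings \cite[Chapter VI]{FW}.)
The commutant of the image of $\rho_{\ell}$ in $\End(\Lambda_{\ell}\otimes\Q)$ is $\End_L(B)\otimes\Q_{\ell}$.
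\item[(B)] (Bloch \cite{Bl}.)
There is an $\Aut(\C/L)$-equivariant homomorphism
$\CH^p(A)_{tors}\to H^{2p-1}_{\text{\'et}}(A,\Q/\Z(p))$
which agrees, up to sign, with the Abel--Jacobi map on homologically trivial torsion cycles.
\end{enumerate}

\begin{lemma}\label{lem: torsion}
There is an integer $m_0>0$, independent of $n$, with the following property.
If $Z$ is the difference of the cycles of two $n$-pairs and $Z$ is torsion modulo algebraic equivalence,
then $m_0\AJ(Z)\in J_{alg}(A)$.
\end{lemma}

\begin{proof}
Put $M=[U(\Z):\Gamma]\cdot\deg(T/S^{\circ})$.
There are at most $M$ $n$-pairs with a given lattice $g^{-1}\Lambda$.
For $a\in\hat{\Z}^{\times}$, choose $\theta\in\Aut(\C/L)$ with $\rho(\theta)=a^b$ by (S).
By \eqref{eqn: conjugate lattice}, $\theta$ preserves the lattice of each $n$-pair.
So $\theta^{M!}$ fixes every $n$-pair, and hence fixes $Z$.

Since algebraically trivial cycles form a divisible group,
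$Z$ is algebraically equivalent to a torsion class $\varepsilon\in\CH_1(A)$.
Then $\theta^{M!}\varepsilon-\varepsilon$ is algebraically trivial.
The automorphism $\theta$ acts by $a^b$ on the Tate module of $A$, and so by $a^{2b}$ on roots of unity.
It therefore acts by $a^b$ on $H^{2p-1}_{\text{\'et}}(A,\Q/\Z(p))$.
Let $e$ be the order of $\AJ(Z)$ in $J(A)/J_{alg}(A)$, which is also the order of $\AJ(\varepsilon)$ there.
By (B), we have $a^{bM!}\equiv1 \bmod e$ for every $a\in\hat{\Z}^{\times}$.
Only finitely many integers $e$ have this property, and we let $m_0$ be their product.
\end{proof}

\begin{lemma}\label{lem: sigma}
Let $m$ be as in Lemma \ref{lem: Hecke}.
There are $\sigma\in\Aut(\C/L)$ and $g_0\in G(\Q)$ such that
\begin{equation*}
\rho_3(\sigma)=1, \qquad m\,g_0\,\rho_2(\sigma)\,g_0^{-1}\Lambda_2\not\subset\Lambda_2.
\end{equation*}
\end{lemma}

\begin{proof}
The image of $\rho_2$ is not contained in the scalars $K\otimes\Q_2$.
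Otherwise, by (F), every $K$-linear endomorphism of $\Lambda_{\Q}$ would belong to $\End(B)\otimes\Q$.
The complex structure of $B$ would then lie in $K\otimes\R$, contrary to the signature being $(3,3)$.
Since $B[6]$ is rational over $L$, the images of $\rho_2$ and $\rho_3$ are a pro-$2$ group and a pro-$3$ group.
So the image of $\rho_2\times\rho_3$ is their product.
We can thus choose $\sigma$ with $\rho_3(\sigma)=1$ and $\rho_2(\sigma)\notin K\otimes\Q_2$.

The transvections span ${\rm Lie}(G)$, so one of them, say $N'$, does not commute with $\rho_2(\sigma)$.
Then $(1+sN')\rho_2(\sigma)(1-sN')$ is a nonconstant polynomial in $s$.
It suffices to take $g_0=1+2^{-j}N'$ with $j$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thm: rank}}\label{ssec: proof}

Suppose that the cycles $Z(t,f)$ span a finite-dimensional space.
We choose $L$ so large that a basis of this space consists of classes of cycles defined over $L$.
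Take $m_0$, $\sigma$ and $g_0$ as in Lemmas \ref{lem: torsion} and \ref{lem: sigma}.
Then $\sigma$ acts trivially on the space, so for every $n$ and every $n$-pair we have
\begin{equation}\label{eqn: relation}
m_0\,\AJ\bigl(Z(t,f)-Z(\sigma t,\sigma f)\bigr)\in J_{alg}(A).
\end{equation}

\subsubsection{Finitely many functions}

We first arrange that many of these relations are expressed by a fixed finite set of analytic functions.
Let $\Delta$ be the group of $\delta\in G(\Q)$ which preserve $\Lambda_{\ell}$ for all $\ell\ne3$
and act trivially on $\Lambda_2/2^j\Lambda_2$.
We take $j$ so large that
\begin{equation}\label{eqn: far}
m\,g\,\rho_2(\sigma)\,g^{-1}\Lambda_2\not\subset\Lambda_2 \qquad \text{for all } g\in g_0\Delta.
\end{equation}
Since $G$ is simply connected and $G(\Q_3)$ is noncompact,
$\Delta$ is dense in $G(\R)$ by strong approximation \cite[Theorem 7.12]{PR}.

As $g$ runs through $g_0\Delta$, the lattice $g\rho(\sigma)g^{-1}\hat{\Lambda}$ takes only finitely many values.
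Indeed, its $3$-component is $\Lambda_3$.
Its other components lie between $b_0^2\Lambda_{\ell}$ and $b_0^{-2}\Lambda_{\ell}$,
where $b_0$ is a common denominator of $g_0$ and $g_0^{-1}$.
The elements $\gamma\in U(\Q)$ for which $\gamma^{-1}\hat{\Lambda}$ is one of these values
form finitely many cosets $\Gamma\gamma$.
Let $\Xi$ be a set of representatives.
By \eqref{eqn: far}, no $\gamma\in\Xi$ satisfies $m\gamma^{-1}\Lambda\subset\Lambda$.

Choose a ball $\Omega\subset D^{\circ}$ such that $\gamma\Omega\subset D^{\circ}$ for all $\gamma\in\Xi$.
Fix a lift $\iota\colon\Omega\to T$ and a lift $\nu\colon\Omega\to{\wedge}^3\Lambda_{\R}$ of the normal function along $\iota$.
For each $\gamma\in\Xi$ and each lift $\iota'\colon\gamma\Omega\to T$, choose $\nu'$ in the same way, and consider the map
\begin{equation*}
\Omega\to{\wedge}^3\Lambda_{\R}, \qquad \tau\mapsto\nu(\tau)-\gamma^{-1}\nu'(\gamma\tau).
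\end{equation*}
Let $\mu_1,\dots,\mu_r$ be these real analytic maps.
By Lemma \ref{lem: Hecke}, none of the homogeneous functions
\begin{equation*}
\varphi_i(\omega)=\langle\mu_i(\tau),\omega\rangle, \qquad \omega\in\ell_{\tau},
\end{equation*}
is linear.

Now let $g\in g_0\Delta$ and $n>0$ satisfy $g\tau_0\in\Omega$ and $ng^{-1}\Lambda\subset\Lambda$.
Together with $t=\iota(g\tau_0)$, they define an $n$-pair $(t,f)$.
By \eqref{eqn: conjugate lattice}, the pair $(\sigma t,\sigma f)$ is given by $\gamma g$ for some $\gamma\in\Xi$,
and then $\sigma t=\iota'(\gamma g\tau_0)$ for some lift $\iota'$.
So \eqref{eqn: AJ pair} and \eqref{eqn: relation} show that there is an index $i$, depending on $g$ and $n$, such that
\begin{equation}\label{eqn: integrality}
m_0\,n^3\,\langle\mu_i(g\tau_0),\,g\,\pi^{\ast}v\rangle\in\Z \qquad \text{for all } v\in H^3_{tr}(A).
\end{equation}

\subsubsection{Restriction to a unipotent line}

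Choose a transvection $N$ with $N\Lambda\subset2^j\Lambda$, and put $u(s)=1+sN$.
Then $u(s)\in\Delta$ for $s\in\Z[1/3]$.
Let $0\ne\omega_0\in\ell_{\tau_0}$.
By Lemma \ref{lem: fourth} and the density of $g_0\Delta$, there is $g_1\in g_0\Delta$ with $g_1\tau_0\in\Omega$ such that
each of the functions $\varphi_i(g_1u(s)\omega_0)$ has nonzero fourth derivative at $s=0$.
By Lemma \ref{lem: reduction} and \eqref{eqn: tr},
$\omega_0$ is a complex linear combination of classes $\pi^{\ast}v$ with $v\in H^3_{tr}(A)$.
So for each $i$ we can choose $v_i\in H^3_{tr}(A)$ such that the real analytic function
\begin{equation*}
\psi_i(s)=\langle\mu_i(g_1u(s)\tau_0),\;g_1u(s)\,\pi^{\ast}v_i\rangle\;\in\;\R
\end{equation*}
satisfies $\psi_i^{(4)}(0)\ne0$.
Hence there are $s_0>0$ and $c_0>0$ such that $g_1u(s)\tau_0\in\Omega$ and
\begin{equation}\label{eqn: bound}
0<|\psi_i^{(4)}(s)|\leq c_0 \qquad (0\leq s\leq s_0, \;\; 1\leq i\leq r).
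\end{equation}

\subsubsection{Divided differences}

Let $b_1>0$ be an integer with $b_1g_1^{-1}\Lambda\subset\Lambda$, and let $Q$ be a power of $3$ with $4r/Q\leq s_0$.
For $k=0,1,\dots,4r$, we apply \eqref{eqn: integrality} to $g=g_1u(k/Q)$ and $n=b_1Q$.
This is allowed because $ng^{-1}=(Q-kN)\,b_1g_1^{-1}$ maps $\Lambda$ into $\Lambda$.
Among these $4r+1$ values of $k$, five have the same index $i$. Call them $k_0,\dots,k_4$. Then
\begin{equation*}
m_0\,b_1^3\,Q^3\,\psi_i(k_a/Q)\in\Z \qquad (0\leq a\leq4).
\end{equation*}
By the mean value theorem for divided differences, there is $s\in[0,s_0]$ such that
\begin{equation*}
\frac{\psi_i^{(4)}(s)}{24}=Q^4\sum_{a=0}^{4}\frac{\psi_i(k_a/Q)}{\prod_{a'\ne a}(k_a-k_{a'})}
\;\in\;\frac{Q}{m_0\,b_1^3\,((4r)!)^4}\,\Z.
\end{equation*}
The numbers $m_0$, $b_1$, $r$ and $c_0$ do not depend on $Q$.
For large $Q$ this contradicts \eqref{eqn: bound}.
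The proof of Theorem \ref{thm: rank} is complete. \qed

\end{document}
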